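\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
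\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Shaf}{Shaf}

\begin{document}

\title{The Shafarevich conjecture\\ for abelian motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Over a given number field, only finitely many abelian motives have given Hodge numbers and are unramified outside a given finite set of places. This is the Shafarevich conjecture for abelian motives with rational coefficients, and we prove it here. The main step attaches to each such motive abelian varieties whose dimension, field of definition and bad places are bounded independently of the motive.

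\subsection{Finiteness theorems}
Throughout, $K$ is a number field, $S$ is a finite set of places of $K$, and $\ell$ is a prime. The basic result is due to Faltings \cite{Fal83}, and to Zarhin \cite{Zar85} in its unpolarized form.

\begin{theorem}[Faltings, Zarhin]\label{faltings}
For each $g$, the $g$-dimensional abelian varieties over $K$ with good reduction outside $S$ fall into finitely many isomorphism classes.
\end{theorem}

Andr\'e \cite{And96a} transferred this to K3 surfaces of a fixed degree, and She \cite{She17} removed the restriction on the degree.

\begin{theorem}[Andr\'e, She]
The K3 surfaces over $K$ with good reduction outside $S$ fall into finitely many isomorphism classes.
\end{theorem}

Takamatsu \cite{Tak20} weakened good reduction to unramifiedness of $H^2$. Fu, Li, Takamatsu and Zou \cite{FLTZ} treated hyper-K\"ahler varieties of a fixed deformation type. All these results concern Hodge structures of K3 type, and their uniformity comes from an embedding into a single orthogonal Shimura variety.

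Finiteness is expected for all pure motives with given Hodge numbers. This is the Shafarevich conjecture for motives; see Koshikawa \cite[Conj.~10.12]{Kos15}, and Fontaine--Mazur \cite{FM95} for the version for Galois representations. We consider \emph{abelian} motives, that is, motives which over $\Qb$ belong to the Tannakian category generated by abelian varieties.

Theorem \ref{faltings} does not apply directly to such a motive $M$. The rank and ramification of $M$ give no evident control on the dimension, the field of definition or the bad places of an abelian variety from which $M$ is cut out. Nor is it enough to bound the number of Galois representations, since the Tate conjecture is open for abelian varieties over number fields.

\begin{theorem}[Main theorem]\label{main}
Let $\underline h=(h^{p,q})_{p,q\in\Z}$ be a finitely supported family of nonnegative integers. The set
\[
\Shaf(K,S,\underline h)=\left\{M\ \left|\ \begin{array}{l} M\textup{ is an abelian motive over }K\\ \textup{with Hodge numbers }\underline h,\\ \textup{and }M_\ell\textup{ is unramified outside }S\end{array}\right.\right\}\Big/\simeq_K
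\]
is finite.
\end{theorem}

\begin{remark}
Motives are taken in the sense of Andr\'e \cite{And96b} and have coefficients in $\Q$. The conjecture in \cite{Kos15} is stated for motives with a lattice. For abelian motives, Theorem \ref{main} proves it up to isogeny, with no condition at the places in $S$. We make no claim about the number of Galois stable lattices in a fixed motive.
\end{remark}

\subsection{Consequences}
The first consequence is immediate from smooth proper base change. The varieties in it are not assumed to lie in a bounded family.

\begin{corollary}
Fix $r$. Consider the smooth projective varieties over $K$ with good reduction outside $S$, with total Betti number at most $r$, and with abelian motive. They have only finitely many motives, and hence only finitely many rational Hodge structures.
\end{corollary}

On a single Shimura variety of abelian type, finiteness of integral points is due to Ullmo \cite{Ull04}. We can let the Shimura datum vary.

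\begin{corollary}\label{shimura}
Fix $n$. Consider adjoint Shimura data $(G,X)$ of abelian type with $\dim X\le n$ and reflex field contained in $K$. Consider Hodge generic points $t\in\Sh_{\mathbb K}(G,X)(K)$, at any neat level $\mathbb K$, which satisfy one of the following conditions.
\begin{enumerate}
\item The $\ell$-adic Galois representation attached to $t$ is unramified outside $S$.
\item The group $G$ is anisotropic over $\Q$, and the image of $\mathbb K$ in $G(\Q_\ell)$ is torsion free.
\end{enumerate}
Then only finitely many data $(G,X)$ have such a point, and these points lie in finitely many Hecke orbits.
\end{corollary}

The last consequence is integral. Write $\Br^0$ for the maximal divisible subgroup of the Brauer group.

\begin{corollary}\label{picard}
Fix $r$. Consider the smooth projective surfaces $X/K$ with good reduction outside $S$ and $b_2(X)\le r$, such that $\h^2(X_{\Qb})$ is a direct summand of $\h^2$ of some abelian variety. Only finitely many lattices occur as $\NS(X_{\Qb})/\mathrm{torsion}$, and the order of $\Br^0(X_{\Qb})^{\Gal(\Qb/K)}$ is bounded.
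\end{corollary}

For K3 surfaces, finiteness of the Picard lattices is the main step of \cite{She17}. Corollary \ref{picard} also covers all surfaces geometrically dominated by a product of curves, with no condition on the curves.

\subsection{Related constructions}
Over $\C$, the abelian varieties that we use come from the construction of Satake and Deligne \cite[2.3]{Del79}. For a single abelian variety, Noot \cite{Noo06} studies the corresponding lifts of Galois representations after an unspecified finite extension. For a single compatible system, Patrikis \cite{Pat16} constructs $\ell$-adic lifts through a central torus with controlled ramification. What is needed here is one extension of $K$ which works for all motives at once. It is provided by Theorem \ref{descent}. The proof of that theorem uses Ribet's method of descent up to isogeny \cite{Rib92}, and the specialization argument of Serre and Tate \cite[\S2]{ST68}.

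\section{Abelian motives}

\subsection{Definitions}
Number fields are subfields of $\Qb\subset\C$, and $\Gamma_K=\Gal(\Qb/K)$. For $k\subset\C$, Andr\'e's motives over $k$ form a semisimple Tannakian category over $\Q$. A motive $M$ has a Betti realization $H_B(M)$, which is a direct sum of polarizable pure Hodge structures. It also has an $\ell$-adic realization $M_\ell=H_B(M)\otimes\Q_\ell$ and a filtered de Rham realization. We write $\langle M\rangle$ for the Tannakian category generated by a motive or Hodge structure $M$.

\begin{definition}
A motive over $k$ is \emph{abelian} if its base change to $\overline k$ lies in $\langle\h^1(B)\rangle$ for some abelian variety $B/\overline k$.
\end{definition}

We use the following facts from \cite[\S2, \S4 and Thm.~0.6.2]{And96b}.

\begin{enumerate}
\item[(M1)] Every motive over $\Qb$ has a model over a number field. For motives $M,N$ over $K$ we have $\Hom(M_{\Qb},N_{\Qb})=\Hom(M_\C,N_\C)$. The group $\Gamma_K$ acts on this space through a finite quotient, compatibly with $\ell$-adic realization, and the invariants are $\Hom(M,N)$.
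\item[(M2)] The functor $H_B$ from abelian motives over $\C$ to Hodge structures is fully faithful.
\item[(M3)] Each $\sigma\in\Aut(\C)$ defines a tensor functor $N\mapsto\sigma N$ on motives over $\C$. It comes with a natural isomorphism $\sigma\colon N_\ell\to(\sigma N)_\ell$ and a natural $\sigma$-linear isomorphism of filtered de Rham realizations. If $N$ is defined over $K$ and $\sigma$ fixes $K$, then $\sigma N=N$ and the first isomorphism is the Galois action.
\end{enumerate}

Suppose that a number field $E$ acts on $N$. For $\epsilon\colon E\to\C$, let $N_\epsilon\subset H_B(N)_\C$ be the subspace on which $E$ acts through $\epsilon$. By (M3),
\begin{equation}\label{conjugate}
\dim \mathrm{Fil}^p(\sigma N)_{\sigma\epsilon}=\dim \mathrm{Fil}^pN_\epsilon\qquad\text{for all }p.
\end{equation}

Let $V=H_B(M)$. The Hodge cocharacter $\mu$ acts on $V^{p,q}$ by $z^p$. The Mumford--Tate group $G=\MT(V)$ is the smallest $\Q$-subgroup of $\GL(V)$ through which $\mu$ factors. We call $x=d\mu(1)\in\Lie G_\C$ the \emph{Hodge element}. It acts on $V^{p,q}$ by $p$, and its complex conjugate acts by $q$, so $x$ determines the Hodge structure.

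The following properties are standard; see \cite[\S3]{Del82} and \cite[1.1]{Del79}. The group $G$ is connected and reductive. It is the stabilizer of the rational tensors of type $(0,0)$ in the spaces $V^{\otimes a}\otimes (V^\vee)^{\otimes b}$, and $\langle V\rangle$ is its category of representations. Conjugation by the Weil operator is a Cartan involution of the derived algebra of $\Lie G_\R$.

\subsection{Neat motives}

\begin{definition}
An abelian motive $M$ over $K$ is \emph{neat} if $M_\ell$ contains a stable $\Z_\ell$-lattice $\Lambda$ such that $\Gamma_K$ acts trivially on $\Lambda/\ell^2\Lambda$.
\end{definition}

Recall Minkowski's lemma: an automorphism of a $\Z_\ell$-lattice which has finite order and is trivial modulo $\ell^2$ is the identity.

\begin{lemma}\label{neat}
Let $M$ be neat over $K$, and let $V=H_B(M)$ and $G=\MT(V)$.
\begin{enumerate}
\item The group $\Gamma_K$ acts on $M_\ell$ through $G(\Q_\ell)$.
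\item The functor $H_B\colon\langle M\rangle\to\langle V\rangle$ is an equivalence.
\item If $N$ is neat over $K$ and $H_B(N)\simeq V$, then $N\simeq M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the space of rational $(0,0)$-tensors in $V^{\otimes a}\otimes(V^\vee)^{\otimes b}$. By (M1) and (M2), the group $\Gamma_K$ preserves $Z\otimes\Q_\ell$ and acts on it through a finite quotient. The intersection of $Z\otimes\Q_\ell$ with $\Lambda^{\otimes a}\otimes(\Lambda^\vee)^{\otimes b}$ is a saturated sublattice, so the action on it is trivial modulo $\ell^2$. By Minkowski's lemma $\Gamma_K$ fixes $Z$. This proves (1).

It also shows that every morphism of Hodge structures between sums of tensor spaces comes from a morphism of motives over $K$. Applying this to projectors gives (2). For (3), apply (2) to the neat motive $M\oplus N$.
\end{proof}

\subsection{Motives with commutative Mumford--Tate group}
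Let $\mathcal C_K$ be the class of abelian motives over $\Qb$ whose Mumford--Tate group is a torus and whose Hodge cocharacter is fixed by $\Gamma_K$. It is closed under direct sums. The next lemma is a form of the universal property of the Serre group.

\begin{lemma}\label{cm}
There are a motive $\bC\in\mathcal C_K$ and a finite extension $K_0/K$ with the following properties. Every member of $\mathcal C_K$ lies in $\langle\bC\rangle$, and it has a model over $K_0$ on which all its endomorphisms are defined.
\end{lemma}

\begin{proof}
Take a member of $\mathcal C_K$, with torus $T$ and cocharacter $\mu$. The conjugates of $\mu$ generate $T$. Hence
\[
X^*(T)\longrightarrow\Z^{\Gamma_\Q/\Gamma_K},\qquad \chi\longmapsto(\langle\chi,\sigma\mu\rangle)_\sigma
\]
is injective. The image attached to a direct sum is the sum of the images attached to the summands. Since $\Z^{\Gamma_\Q/\Gamma_K}$ is noetherian, we can choose $\bC$ with maximal image.

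For any $\bD\in\mathcal C_K$, the projection $\MT(H_B(\bC\oplus\bD))\to\MT(H_B(\bC))$ is then an isomorphism. By (M2) we get $\bD\in\langle\bC\rangle$. Choose $K_0\supset K$ over which $\bC$ has a neat model, and apply Lemma \ref{neat}(2).
\end{proof}

We will recognize members of $\mathcal C_K$ as follows.

\begin{lemma}\label{rankone}
Let $\bD$ be an abelian motive over $\Qb$ with an action of a number field $E$, such that $\dim_EH_B(\bD)=1$. Suppose that for every $\sigma\in\Gamma_K$ there is an $E$-linear isomorphism $\sigma\bD\simeq\bD$. Then $\bD\in\mathcal C_K$.
\end{lemma}

\begin{proof}
The Mumford--Tate group lies in $\Res_{E/\Q}\mathbb G_m$. The Hodge cocharacter is $(p_\epsilon)_\epsilon$, where $p_\epsilon$ is the Hodge weight of the line $\bD_\epsilon$. By \eqref{conjugate} we have $p_{\sigma\epsilon}=p_\epsilon$ for $\sigma\in\Gamma_K$.
\end{proof}

\begin{corollary}\label{center}
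Let $M$ be neat over $K$, with Mumford--Tate group $G$. Every representation of $G^{\mathrm{ab}}$, regarded as a Hodge structure, lies in $\langle H_B(\bC)\rangle$.
\end{corollary}

\begin{proof}
An irreducible representation of a torus has dimension one over its field of endomorphisms. By Lemma \ref{neat}(2), it comes from a motive over $K$ on which this field acts. Now apply Lemmas \ref{rankone} and \ref{cm}.
\end{proof}

\section{A uniform construction of abelian varieties}

In this section we assume that $i\in K$. Let $M$ be a neat abelian motive over $K$ of rank at most $r$. Let $V$, $G$ and $x$ be its Betti realization, Mumford--Tate group and Hodge element. Fix a nonabelian $\Q$-simple ideal $\g$ of $\Lie G$. We attach an abelian variety to $\g$, and then descend it to a field which does not depend on $M$.

\subsection{Representations of a simple factor}
The subspace $\g\subset\End(V)$ is a Hodge substructure of weight $0$. By Lemma \ref{neat} it is the realization of a submotive $\bg\subset M\otimes M^\vee$ over $K$, and the bracket is a morphism over $K$.

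The centroid $F=\End_\g(\g)$ is a number field. It commutes with $G$, so it also acts on $\bg$ over $K$. The decomposition of $\g_\C$ into simple factors is
\[
\g_\C=\bigoplus_{\tau\colon F\to\C}\g_\tau .
\]
Let $x_\g=\sum_\tau x_\tau$ be the component of $x$ in $\g_\C$. The element $x+\bar x$ is central, so $\bar x_\g=-x_\g$. We call $\tau$ \emph{active} if $x_\tau\ne0$.

\begin{lemma}\label{active}
The set of active embeddings is nonempty and is stable under $\Aut(\C/K)$.
\end{lemma}

\begin{proof}
If $x_\g=0$, then $\mu$ acts trivially on $\g$. So does $G$, by minimality, which is absurd. The operator $\mathrm{ad}\,x_\tau$ is semisimple, with integer eigenvalues and trace zero. Hence $\tau$ is active if and only if $\mathrm{Fil}^1\g_\tau\neq0$. The second assertion now follows from \eqref{conjugate}.
\end{proof}

The group $\Aut(\C)$ acts on isomorphism classes of representations of $\g_\C$ by $\sigma Y=Y\otimes_{\C,\sigma}\C$.

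\begin{lemma}\label{orbit}
There is an $\Aut(\C)$-orbit $\Omega$ of irreducible representations of $\g_\C$ with the following properties.
\begin{enumerate}
\item Each $Y\in\Omega$ is nontrivial on exactly one factor $\g_{\tau(Y)}$.
\item If $\tau(Y)$ is active, then $x_\g$ has exactly two eigenvalues on $Y$, and they differ by $1$.
\item The complex conjugate of $Y$ is isomorphic to $Y^\vee$.
\item The sum $\sum_{Y\in\Omega}(\dim Y)^2$ is bounded in terms of $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an abelian variety $B$ with $V\in\langle H^1(B,\Q)\rangle$, and let $G_B$ be the Mumford--Tate group of $H^1(B,\Q)$. The surjection $G_B\to G$ identifies $\g$ with an ideal of $\Lie G_B$, compatibly with Hodge elements.

Each irreducible constituent of $H^1(B,\C)$ under $\Lie G_{B,\C}$ is a tensor product of a character of the center and irreducible representations of the simple factors. Consider the nontrivial tensor factors which belong to one of the $\g_\tau$. They form a nonempty finite set of representations of $\g_\C$, stable under $\Aut(\C)$. Let $\Omega$ be an orbit in this set. Then (1) holds.

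The Hodge element has eigenvalues $0$ and $1$ on $H^1(B,\C)$. So any two eigenvalues of $x_\tau$ on a tensor factor differ by $0$ or $\pm1$. A nonzero element of $\g_\tau$ cannot act as a scalar in a nontrivial representation. This gives (2).

The Weil operator induces a Cartan involution $\theta$ of $\g_\R$, and $\theta$ is an inner automorphism of $\g_\C$. A Hermitian form on $Y$ invariant under the compact real form identifies $\overline Y$ with $Y^\vee\circ\theta\simeq Y^\vee$. This gives (3).

The group $\Aut(\C)$ permutes the $\tau$ transitively, so $\tau=\tau(Y)$ is active for some $Y\in\Omega$. Choose a Cartan subalgebra of $\g_\tau$ containing $x_\tau$, and positive roots for which $x_\tau$ is dominant. Then $x_\tau$ is a nonzero sum of fundamental coweights. Let $\varpi$ be the highest weight of $Y$. Since $x_\tau$ has trace zero on $Y$, (2) gives $\langle\varpi,x_\tau\rangle<1$.

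In an irreducible root system every fundamental weight pairs positively with every fundamental coweight. Hence $\varpi$ lies in a finite set which depends only on the root system. As $\dim\g\le r^2$, this bounds $\dim Y$ in terms of $r$. All members of $\Omega$ have the same dimension, and Weyl's formula bounds the number of irreducible representations of that dimension. This gives (4).
\end{proof}

\subsection{The abelian variety}
The annihilator of $\bigoplus_{Y\in\Omega}Y$ in the enveloping algebra of $\g_\C$ is stable under $\Aut(\C)$. It therefore defines a quotient $R$ of the enveloping algebra of $\g$, with
\[
R\otimes\C=\prod_{Y\in\Omega}\End(Y).
\]
Since $\Omega$ is a single orbit, the center $L$ of $R$ is a field, and $\Hom(L,\C)=\Omega$ as $\Aut(\C)$-sets. By Lemma \ref{orbit}(3), complex conjugation commutes with $\Aut(\C)$ on this set. So $L$ is totally real or CM, and $E=L(\sqrt{-1})$ is a CM field. Put
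\[
W=R\otimes_LE,\qquad \Delta=(R\otimes_LE)^{\mathrm{op}},\qquad n=\dim_EW.
\]
Let $\g$ act on $W$ by left multiplication and $\Delta$ by right multiplication. The action of $\g$ is faithful. The dimension $\dim_\Q W$ is bounded in terms of $r$, and
\begin{equation}\label{commutant}
\End_{\g,\Delta}(W)=E.
\end{equation}

For $\epsilon\colon E\to\C$, the space $W_\epsilon$ is a multiple of one representation $Y\in\Omega$. Write $\tau(\epsilon)=\tau(Y)$. Then $\tau(\sigma\epsilon)=\sigma\tau(\epsilon)$, and $\tau(\bar\epsilon)=\tau(\epsilon)$ by Lemma \ref{orbit}(3). Define rational numbers $z_\epsilon$ as follows.
\begin{itemize}
\item If $\tau(\epsilon)$ is active, $z_\epsilon$ is the number such that $x_\g+z_\epsilon$ has eigenvalues $0$ and $1$ on $W_\epsilon$. It is rational because $x_\g$ has trace zero.
\item If $\tau(\epsilon)$ is not active, $z_\epsilon=1$ when $\epsilon(\sqrt{-1})=i$, and $z_\epsilon=0$ otherwise.
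\end{itemize}
Let $z=(z_\epsilon)\in E\otimes\C$, and let $y=x_\g+z\in\End(W_\C)$.

\begin{prop}\label{hodge}
The operator $y$ is the Hodge element of a polarizable Hodge structure of type $\{(1,0),(0,1)\}$ on $W$. The algebra $\Delta$ acts by Hodge endomorphisms, and $\g\to\End(W)$ is a morphism of Hodge structures.
\end{prop}

\begin{proof}
The operator $y$ is semisimple with eigenvalues $0$ and $1$. We have $z_{\bar\epsilon}=1-z_\epsilon$. In the active case this follows from $\bar x_\g=-x_\g$, and in the other case it is clear. Thus $\bar y=1-y$, and $y$ defines a Hodge structure of the stated type. It commutes with $\Delta$, and $[y,\xi]=[x_\g,\xi]$ for $\xi\in\g$. Only polarizability remains.

Let $H\subset\GL(W)$ be the product of the connected semisimple group with Lie algebra $\g$ and the torus $\{e\in E^\times:e\bar e=1\}$. This torus is compact over $\R$. The element
\[
i(2y-1)=2ix_\g+i(2z-1)
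\]
lies in $\Lie H_\R$. So the circle group of the Hodge structure lies in $H(\R)$, and in particular so does the Weil operator $C$. Conjugation by $C$ induces $\theta$ on $\g_\R$, and is therefore a Cartan involution of $H_\R$.

By \cite[Lemme~2.8]{Del72} there is an $H$-invariant bilinear form $\psi$ on $W_\R$ such that $\psi(u,Cv)$ is symmetric and positive definite. Since $C^2=-1$, the form $\psi$ is alternating. The space of $H$-invariant alternating forms is defined over $\Q$, and positivity is an open condition on it. So $\psi$ can be chosen rational.
\end{proof}

Let $A$ be a complex abelian variety with $H^1(A,\Q)=W$, and put $\bW=\h^1(A)$. By (M2), both $\Delta$ and $\bg_\C$ act on $\bW$. We also record that $\MT(W)\subset\mathbb G_m\cdot H$.

\subsection{Conjugates}
Let $\sigma\in\Aut(\C/K)$. Since $\bg$ is defined over $K$, both $\bg_\C$ and $\Delta$ act on $\sigma\bW=\h^1(\sigma A)$. We call an isomorphism $\sigma\bW\to\bW$ \emph{admissible} if it respects these two actions.

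\begin{prop}\label{admissible}
For each $\sigma\in\Aut(\C/K)$ there is an admissible isomorphism $\sigma\bW\to\bW$. It is unique up to multiplication by $E^\times$.
\end{prop}

\begin{proof}
Uniqueness follows from \eqref{commutant}. Let $W'=H_B(\sigma\bW)$. The map $\sigma\colon W\otimes\Q_\ell\to W'\otimes\Q_\ell$ is $\Delta$-linear and satisfies $\sigma(\xi w)=\sigma(\xi)\sigma(w)$ for $\xi\in\g\otimes\Q_\ell$.

By Lemma \ref{neat}(1), $\sigma$ acts on $\g\otimes\Qb_\ell$ as $\Ad(\gamma)$, where $\gamma$ is a $\Qb_\ell$-point of the simply connected group with Lie algebra $\g$. This group acts on $W$ and commutes with $\Delta$. Hence $\sigma\circ\gamma^{-1}$ is an isomorphism of $(\g,\Delta)$-modules over $\Qb_\ell$. Invertibility is a Zariski open condition on the $\Q$-vector space $\Hom_{\g,\Delta}(W',W)$. So there is an isomorphism $u\colon W'\to W$ of $(\g,\Delta)$-modules over $\Q$.

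By (M2) it suffices to show that $u$ preserves the Hodge structures. Use $u$ to transport the Hodge element of $W'$ to an operator $y'$ on $W_\C$. It commutes with $\Delta$, and $[y',\xi]=[x_\g,\xi]$ for $\xi\in\g$. By \eqref{commutant}, $y'=x_\g+z'$ for some $z'\in E\otimes\C$.

The eigenvalues of $y'$ are $0$ and $1$. This forces $z'_\epsilon=z_\epsilon$ when $\tau(\epsilon)$ is active. Suppose that $\tau(\epsilon)$ is not active. By Lemma \ref{active}, neither is $\tau(\sigma^{-1}\epsilon)$. Then \eqref{conjugate} gives
\[
nz'_\epsilon=\dim \mathrm{Fil}^1W'_\epsilon=\dim \mathrm{Fil}^1W_{\sigma^{-1}\epsilon}=nz_{\sigma^{-1}\epsilon}=nz_\epsilon ,
\]
where the last equality holds because $\sigma$ fixes $i$. Thus $y'=y$.
\end{proof}

\begin{corollary}
The abelian variety $A$ has a model over $\Qb$.
\end{corollary}

\begin{proof}
Polarize $A$. Its conjugates under $\Aut(\C/\Qb)$ are isogenous to $A$, so they form countably many isomorphism classes of polarized abelian varieties. A complex point of the moduli space with countable orbit is algebraic.
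\end{proof}

From now on $A$ denotes such a model. By (M1), the actions of $\bg$ and $\Delta$ and the admissible isomorphisms are defined over $\Qb$.

\subsection{Uniform descent}
So far we have no bound on the discriminant of $E$, on the ramification of $\Delta$, or on the degrees of the isogenies between the conjugates of $A$. The following theorem needs none of these.

\begin{theorem}\label{descent}
Assume that $S$ contains the places above $\ell$. There is a finite extension $K^*/K$, depending only on $K$, $S$, $\ell$ and $r$, with the following property. If $\bg_\ell$ is unramified outside $S$, then $A$ is isogenous to $B_{\Qb}$ for an abelian variety $B/K^*$ with good reduction at all places not above $S$.
\end{theorem}

Let $K_0$ be the field of Lemma \ref{cm}. Let $\cE$ be the set of pairs $(\sigma,u)$, where $\sigma\in\Gamma_{K_0}$ and $u\colon\sigma\bW\to\bW$ is admissible. It is a group under
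\[
(\sigma,u)(\sigma',u')=(\sigma\sigma',u\circ\sigma(u')).
\]
By Proposition \ref{admissible} it is a central extension
\[
1\longrightarrow E^\times\longrightarrow\cE\longrightarrow\Gamma_{K_0}\longrightarrow1 .
\]
The group $\cE$ acts on $\bW_\ell$ by $\rho(\sigma,u)=u\circ\sigma$, and this extends the action of $E^\times$. The operator $\rho(\sigma,u)$ commutes with $\Delta$. Conjugation by it induces the Galois action of $\sigma$ on $\bg_\ell$.

Choose a model of $A$, with its actions of $\Delta$ and $\bg$, over a number field $K_A\supset K_0$. It gives a homomorphic section $s_A\colon\Gamma_{K_A}\to\cE$, and $\rho\circ s_A$ is the usual Galois representation on $H^1(A,\Q_\ell)$. We have no control over $K_A$, and we enlarge it freely.

\begin{lemma}\label{determinant}
After enlarging $K_A$, there is a homomorphism $\delta\colon\cE\to E^\times$ such that $\delta\circ s_A=1$ and $\delta(e)=e^n$ for $e\in E^\times$.
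\end{lemma}

\begin{proof}
Let $\bD=\bigwedge^n_E\bW$. By Proposition \ref{admissible} and Lemma \ref{rankone}, it belongs to $\mathcal C_K$. By Lemma \ref{cm} it has a model over $K_0$ on which $E$ acts. This model identifies $\sigma\bD$ with $\bD$ for $\sigma\in\Gamma_{K_0}$. Set
\[
\delta(\sigma,u)={\textstyle\bigwedge^n_E}\,u\in\Aut_E(\bD)=E^\times .
\]
This is a homomorphism, and $\delta(e)=e^n$. The model of $A$ gives a second model of $\bD$ over $K_A$. By (M1) the two models agree over a finite extension, and $\delta\circ s_A$ is trivial on its Galois group.
\end{proof}

\begin{lemma}\label{inertia}
Let $w$ be a finite place of $\Qb$ not above $\ell$, and let $I_w\subset\Gamma_{K_0}$ be its inertia group. Suppose that $I_w$ acts trivially on $\bg_\ell$. Then there is a unique section $s_w\colon I_w\to\cE$ with $\rho\circ s_w=1$. It is a homomorphism, and it agrees with $s_A$ on an open subgroup of $I_w$.
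\end{lemma}

\begin{proof}
Let $(\sigma,u)\in\cE$ with $\sigma\in I_w$. Then $\rho(\sigma,u)$ commutes with $\g$ and $\Delta$. By \eqref{commutant} it lies in $E\otimes\Q_\ell$, and in particular it is semisimple.

By Grothendieck's monodromy theorem, $\rho\circ s_A$ is unipotent on an open subgroup of $I_w$. It is therefore trivial on that subgroup. By the criterion of N\'eron--Ogg--Shafarevich \cite[Thm.~1]{ST68}, $A$ extends to an abelian scheme over the valuation ring of $w$. Let $A_0$ be its special fiber.

The element $\sigma$ preserves this valuation ring and acts trivially on its residue field. So the special fiber of $\sigma A$ is also $A_0$. Identify both $H^1(A,\Q_\ell)$ and $H^1(\sigma A,\Q_\ell)$ with $H^1(A_0,\Q_\ell)$. Then the map $\sigma$ between them becomes the identity.

The isomorphism $u$ comes from a quasi-isogeny between $A$ and $\sigma A$. This specializes to an element of $\End(A_0)\otimes\Q$ which acts on $H^1(A_0,\Q_\ell)$ as $\rho(\sigma,u)$. The field $E$ also specializes to a subfield of $\End(A_0)\otimes\Q$. Since $\End(A_0)\otimes\Q_\ell$ acts faithfully on $H^1(A_0,\Q_\ell)$, we obtain
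\[
\rho(\sigma,u)\in(\End(A_0)\otimes\Q)\cap(E\otimes\Q_\ell)=E .
\]
So exactly one lift of $\sigma$ lies in $\ker\rho$. The remaining assertions follow from this uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{descent}]
Below, $w$ ranges over the finite places of $\Qb$ not above $S$. Let $\mu_E$ be the group of roots of unity in $E$. The group $P=E^\times/\mu_E$ is torsion free, and we write it additively. Let $\nu\colon\cE\to P$ be induced by $\delta$. Since $\nu(E^\times)=nP$, it induces a homomorphism
\[
\bar\nu\colon\Gamma_{K_0}\longrightarrow P/nP ,
\]
which is trivial on $\Gamma_{K_A}$.

By Lemmas \ref{determinant} and \ref{inertia}, the homomorphism $\nu\circ s_w$ vanishes on an open subgroup of $I_w$. Its image is finite, and hence zero. So $\ker\bar\nu=\Gamma_{K_1}$, where $K_1/K_0$ is abelian of exponent dividing $n$ and is unramified outside $S$. By Hermite--Minkowski, $K_0$ has only finitely many extensions of degree at most $n$ unramified outside $S$. The field $K_1$ lies in their compositum, so $[K_1:K_0]$ is bounded.

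Put $\cE_1=\ker\nu$. We have an exact sequence
\[
1\longrightarrow\mu_E\longrightarrow\cE_1\longrightarrow\Gamma_{K_1}\longrightarrow1 .
\]
The group $\cE_1$ contains every $s_w(I_w)$, and it contains $s_A(\Gamma_{K_A})$ with finite index. Thus $\rho(\cE_1)$ is compact and preserves a lattice $\Lambda\subset\bW_\ell$.

Let $\cE_2$ be the kernel of the action of $\cE_1$ on $\Lambda/\ell^2\Lambda$. Its index in $\cE_1$ is bounded in terms of $\ell$ and $r$. It contains every $s_w(I_w)$, and the image under $s_A$ of an open subgroup. By Minkowski's lemma it meets $\mu_E$ trivially. Hence $\cE_2$ maps isomorphically onto an open subgroup $\Gamma_{K_2}\subset\Gamma_{K_0}$ which has bounded index and contains every $I_w$. By Hermite--Minkowski again, $K_2$ lies in a number field $K^*$ depending only on $K$, $S$, $\ell$ and $r$.

Write $s(\sigma)=(\sigma,u_\sigma)$ for the inverse isomorphism $\Gamma_{K_2}\to\cE_2$. Choose a finite Galois extension $K_3/K_2$, containing $K_A$, such that $s=s_A$ on $\Gamma_{K_3}$. Then $u_\sigma$ is defined over $K_3$ and depends only on the image of $\sigma$ in $\Gal(K_3/K_2)$. Moreover $u_{\sigma\sigma'}=u_\sigma\circ\sigma(u_{\sigma'})$.

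We now descend as in \cite[Thm.~8.2]{Rib92}. Over $\Qb$ we have $\h^1(\Res_{K_3/K_2}A)=\bigoplus_\sigma\sigma\bW$. The matrix
\[
\frac1{[K_3:K_2]}\bigl(u_\sigma^{-1}u_{\sigma'}\bigr)_{\sigma,\sigma'}
\]
is a Galois invariant idempotent. It cuts out an abelian variety $B/K_2$ such that $B_{\Qb}$ is isogenous to $A$ and $\Gamma_{K_2}$ acts on $H^1(B_{\Qb},\Q_\ell)$ through $\rho\circ s$.

On $I_w$ we have $s=s_w$, since both sections take values in $\cE_2$. So $\rho\circ s$ is trivial on $I_w$, and $B$ has good reduction at the place below $w$. Base change to $K^*$ completes the proof.
\end{proof}

\section{Proof of theorem}

\subsection{The main theorem}
We restate the result to be proved.

\begin{theorem}\label{mainagain}
For all $K$, $S$ and $\underline h$, the set $\Shaf(K,S,\underline h)$ is finite.
\end{theorem}

Put $r=\sum h^{p,q}$, and add the places above $\ell$ to $S$. We begin by passing to Hodge structures.

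\begin{lemma}\label{reduction}
There is a finite Galois extension $K'/K$, containing $i$, over which every member of $\Shaf(K,S,\underline h)$ is neat. Only finitely many members have a given Hodge structure.
\end{lemma}

\begin{proof}
Let $K'$ be the compositum of $K(i)$ with all Galois extensions of $K$ which are unramified outside $S$ and have degree at most $|\GL_r(\Z/\ell^2\Z)|$. It is a number field by Hermite--Minkowski, and it has the first property.

If $H_B(M)\simeq H_B(N)$, then Lemma \ref{neat}(3) gives an isomorphism $f\colon M_{K'}\to N_{K'}$. By (M1), the conjugates of $f$ define an isomorphism
\[
M\otimes\h(\operatorname{Spec}K')\simeq N\otimes\h(\operatorname{Spec}K')
\]
over $K$. So $N$ is a direct summand of $M\otimes\h(\operatorname{Spec}K')$. By semisimplicity, this motive has finitely many summands up to isomorphism.
\end{proof}

Replace $K$ by $K'$, and $S$ by the set of places above it. It remains to show that the neat members of $\Shaf(K,S,\underline h)$ have finitely many Hodge structures.

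\begin{prop}\label{universal}
There is an abelian motive over $\Qb$ whose Betti realization $U$ has the following property. Let $M$ be a neat motive over $K$ of rank at most $r$, unramified outside $S$, with Mumford--Tate group $G$. Then there is a surjection $\Lie\MT(U)\to\Lie G$ over $\Q$ which respects Hodge elements.
\end{prop}

\begin{proof}
Apply Theorem \ref{descent} to all such $M$ and all nonabelian $\Q$-simple ideals $\g\subset\Lie G$. The resulting abelian varieties over $K^*$ have bounded dimension and good reduction outside $S$. By Theorem \ref{faltings} they form a finite list $B_1,\dots,B_m$. With $\bC$ as in Lemma \ref{cm}, put
\[
U=H_B(\bC)\oplus\bigoplus_{j}H^1(B_j(\C),\Q).
\]

Each $\g$ is a Hodge substructure of some $\End(H^1(B_j(\C),\Q))$, so it lies in $\langle U\rangle$. By Corollary \ref{center}, so does a faithful representation of $G^{\mathrm{ab}}$. Let $V^\flat$ be the direct sum of this representation and all the $\g$. Then $V^\flat\in\langle U\rangle$, and we have surjections
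\[
\MT(U)\longrightarrow\MT(V^\flat)\longleftarrow G
\]
which respect Hodge cocharacters. The kernel of the second is the center of the derived group of $G$, which is finite. Passing to Lie algebras gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainagain}]
Write $\mathfrak m=\Lie\MT(U)=\mathfrak s\oplus\mathfrak z$, with $\mathfrak s$ semisimple and $\mathfrak z$ the center. Let $x_U$ be the Hodge element and $x_{\mathfrak z}$ its central component. The conjugates of $x_{\mathfrak z}$ under $\Aut(\C)$ span $\mathfrak z_\C$, by minimality of the Mumford--Tate group.

Let $M$ be a neat member of $\Shaf(K,S,\underline h)$. By Proposition \ref{universal}, $V=H_B(M)$ is a semisimple representation of $\mathfrak m$ on which $x_U$ acts as the Hodge element. This representation determines the Hodge structure, and it is determined by its complexification. So it suffices to show that the irreducible constituents of $V_\C$ lie in a finite set independent of $M$.

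Such a constituent is $Y\otimes\chi$, where $Y$ is an irreducible representation of $\mathfrak s_\C$ and $\chi$ is a linear form on $\mathfrak z_\C$. Since $\dim Y\le r$, there are finitely many choices for $Y$. Taking the trace of $x_U$ shows that $\chi(x_{\mathfrak z})$ is the average of at most $r$ integers $p$ which occur in the support of $\underline h$. It therefore lies in a finite set $\Sigma\subset\Q$ depending only on $\underline h$.

As $V$ is defined over $\Q$, every conjugate of $Y\otimes\chi$ is again a constituent. Hence $\chi(\sigma x_{\mathfrak z})\in\Sigma$ for all $\sigma\in\Aut(\C)$. A finite set of the vectors $\sigma x_{\mathfrak z}$ spans $\mathfrak z_\C$, so there are finitely many choices for $\chi$.
\end{proof}

\subsection{Shimura varieties}

\begin{proof}[Proof of Corollary \ref{shimura}]
We first bound $\dim G$. Write $G=\prod_j\Res_{F_j/\Q}G_j$ with $G_j$ absolutely simple. Each $G_j$ is noncompact at some real place, and the total number of noncompact places is at most $n$. There are finitely many Hermitian symmetric domains of dimension at most $n$, so $\dim G_j$ is bounded. Since $K$ contains the reflex field, the set of noncompact places of $F_j$ is stable under $\Gamma_K$. Its translates under $\Gamma_\Q$ cover $\Hom(F_j,\C)$. Hence $[F_j:\Q]\le n[K:\Q]$.

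By Milne \cite[Thm.~3.31]{Mil94}, an adjoint Shimura variety of abelian type at neat level is a fine moduli space of abelian motives with additional structure. In particular, if $h\in X$ lies above $t$, there is an abelian motive $M$ over $K$ with Hodge structure $(\Lie G,\Ad\circ h)$. Its $\ell$-adic realization is the adjoint of the representation attached to $t$. Since $t$ is Hodge generic, the Mumford--Tate group of $M$ is $G$.

In case (2) we claim that $M_\ell$ is unramified away from $\ell$. Over a finite extension containing $i$ where $M$ is neat, Section 3 attaches an abelian variety $A$ to each $\Q$-simple ideal $\g$ of $\Lie G$. Its Mumford--Tate group lies in $\mathbb G_m\cdot H$, whose derived group is anisotropic. So it has no nontrivial unipotent rational point. By Morita's conjecture, proved by Lee \cite{Lee12}, such an abelian variety has potentially good reduction everywhere. Since $\bg$ embeds in $\h^1(A)\otimes\h^1(A)^\vee$, the inertia groups away from $\ell$ have finite image in $G(\Q_\ell)$. They lie in a torsion free subgroup, which proves the claim.

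In both cases Theorem \ref{main} leaves finitely many Hodge structures $(\Lie G,\Ad\circ h)$, and hence finitely many pairs $(G,h)$ up to isomorphism. Finally, $G(\Q)$ has finite index in the group of $\Q$-automorphisms of $G$. So each isomorphism class accounts for finitely many orbits of $G(\Q)$ on $X$.
\end{proof}

\subsection{Picard lattices}

\begin{proof}[Proof of Corollary \ref{picard}]
By Theorem \ref{main} the motives $N=\h^2(X)(1)$ form a finite set, so we may fix $N$. Enlarge $K$ so that $N$ is neat and is a direct summand of $\h^1(B)\otimes\h^1(B)^\vee$ for an abelian variety $B/K$. This can only increase the group of invariant Brauer classes. Write $H_B(N)=V_0\oplus T$, where $V_0$ is the space of Hodge classes and $T$ is the complementary Hodge substructure. By Lemma \ref{neat}, $\Gamma_K$ fixes $V_0$.

For a prime $p$, let $O_p$ be the image of $\Z_p[\Gamma_K]$ in $\End(T\otimes\Q_p)$, and let $J_p$ be the image of the augmentation ideal. Then $O_p/J_p$ is a quotient of $\Z_p$. We claim that it is finite for all $p$ and zero for almost all $p$.

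By \cite{Fal83}, the Galois module $\End(H^1(B_{\Qb},\Q_p))$ is semisimple and its invariants are spanned by endomorphisms of $B$. These are Hodge classes, so $T\otimes\Q_p$ has no trivial constituent. As a left module $O_p\otimes\Q$ embeds in a power of $T\otimes\Q_p$. Hence $O_p/J_p$ is finite.

For large $p$, the module $B[p]$ is semisimple with commutant $\End(B)/p$, by \cite[5.4]{Zar85}. Then $\End(B[p])$ is also semisimple for large $p$, by \cite{Ser94}. Let $T_\Z=T\cap\End(H^1(B(\C),\Z))$. For large $p$, the submodule $T_\Z/p$ meets $\End(B)/p$ trivially, so it has no trivial composition factor. By the Brauer--Nesbitt theorem and the embedding above, neither has $O_p/p$. This proves the claim.

Put $e=\prod_p|O_p/J_p|$. Then $e\in J_p$ for all $p$. So $e$ annihilates every $\Z_p[\Gamma_K]$-subquotient of $T\otimes\Q_p$ on which $\Gamma_K$ acts trivially. The integer $e$ depends on $N$ and not on $X$.

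As in \cite[\S4]{She17}, we read off the discriminant from the transcendental lattice. The lattice $\Lambda=H^2(X(\C),\Z(1))/\mathrm{torsion}$ is unimodular. By the Lefschetz theorem, $\Lambda_0=\Lambda\cap V_0$ is $\NS(X_{\Qb})/\mathrm{torsion}$. Its orthogonal complement is $T_X=\Lambda\cap T$. There are Galois equivariant isomorphisms
\[
\Lambda_0^\vee/\Lambda_0\simeq\Lambda/(\Lambda_0\oplus T_X)\simeq T_X^\vee/T_X .
\]
The action on the left is trivial, so $e$ annihilates the right side. The discriminant of $\Lambda_0$ is thus at most $e^r$ in absolute value. There are finitely many lattices of bounded rank and discriminant \cite[Ch.~9, Thm.~1.1]{Cas78}.

Finally, the Kummer sequence identifies $\Br^0(X_{\Qb})$ with $(\Lambda/\Lambda_0)\otimes\Q/\Z=T/T_X^\vee$. Its invariants are annihilated by $e$, so they have order at most $e^r$.
\end{proof}

\end{document}
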